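\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\coker}{coker}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

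\begin{document}

\title{Obstructions to Crepant Categorical Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ordinary double point of dimension at least four has no
birational, strongly crepant categorical resolution. The same holds for
every isolated weighted homogeneous hypersurface singularity of minimal
exponent greater than two, and for a corresponding class of complete
intersections. The resolution may be any smooth dg category that is
proper over the singular variety. The obstruction comes from the
vanishing of the circle action on the Hochschild homology of a
compactification.

For resolutions that embed in the derived category of a smooth variety we
obtain more. No isolated $1$-rational complete intersection singularity
has a strongly crepant one. In dimension at least four, the cone over a
smooth Fano hypersurface has one exactly when the blow-up of its vertex
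is crepant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the existence problem for crepant categorical
resolutions. Many Gorenstein singularities have no crepant resolution by
a variety. Following Van den Bergh~\cite{VdB} and Kuznetsov~\cite{Kuz1},
one looks instead for a smooth category that has the formal properties of
the derived category of a crepant resolution. Such categories exist for
Gorenstein quotient singularities and for many cones, including cases in
which no variety will do.

The problem is to decide which singularities can be resolved in this way.
To our knowledge it was open already for the ordinary double point of
dimension at least four. Nonexistence is difficult because the category
is arbitrary: it need not come from a variety or a sheaf of algebras, and
it need not carry a bounded $t$-structure. We give an obstruction that
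requires none of these, and use it to answer the question in the negative
for double points and for a large class of other singularities.

\subsection{Categorical resolutions}
We work over $\C$. A dg category is called $X$-linear if it is a module
over $\Perf(X)$. Two objects $F,G$ of such a category have a mapping
complex $\sHom_X(F,G)$ of quasi-coherent sheaves on $X$. The following is
Kuznetsov's notion~\cite{Kuz1,Kuz2}, stated for dg categories.

\begin{Definition}\label{def:res}
Let $X$ be a Gorenstein variety. A \emph{categorical resolution} of $X$
is an $X$-linear dg category $\cC$, with an object $\sO$, such that
\begin{itemize}
\item[(R1)] $\cC$ is smooth over $\C$;
\item[(R2)] each $\sHom_X(F,G)$ has bounded coherent cohomology;
\item[(R3)] the map $\cO_X\to\sHom_X(\sO,\sO)$ is an isomorphism.
\end{itemize}
It is \emph{strongly crepant} if its relative Serre functor is the
identity, that is, if
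\begin{itemize}
\item[(R4)] there is an isomorphism of bimodules
$\sHom_X(F,G)^\vee\cong\sHom_X(G,F)$.
\end{itemize}
It is \emph{birational} if $\sO$ generates $\cC$ over the smooth locus of
$X$. It is \emph{geometric} if it is an $X$-linear admissible subcategory
of $\Perf(Z)$, with $Z$ smooth over $\C$ and projective over $X$.
\end{Definition}

Here $(-)^\vee$ is the derived $\cO_X$-dual. Condition (R3) says that the
functor $\sO\otimes-:\Perf(X)\to\cC$ is fully faithful. Birationality
says that this functor is an equivalence over the smooth locus. A crepant
resolution $Z\to X$ gives an example, $\cC=\Perf(Z)$, with all of the
above properties.

\medskip\noindent
{\bf The main theorem.}
Give the variables $x_1,\dots,x_N$ positive integer weights
$w_1,\dots,w_N$. Let $f_1,\dots,f_c$, with $c\geq1$, be a regular
sequence of weighted homogeneous polynomials without linear terms, of
degrees $e_1\leq\dots\leq e_c$. Assume that
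\[ X_0=\{f_1=\dots=f_c=0\} \]
has dimension $d\geq3$ and is smooth away from the origin.

\begin{Theorem}\label{thm:main}
Suppose that
\[ (\dagger)\qquad\qquad \sum_i w_i-\sum_j e_j>e_1. \]
If a Gorenstein variety $X$ has a point at which it is analytically
isomorphic to $(X_0,0)$, then $X$ has no birational, strongly crepant
categorical resolution.
\end{Theorem}

For a hypersurface, $(\dagger)$ says that the minimal exponent
$\sum w_i/e_1$ is greater than $2$. A simple singularity of dimension $d$
and Coxeter number $h$ has minimal exponent $d/2+1/h$. Ordinary double
points of dimension two and three have crepant resolutions \'etale
locally. We therefore obtain the following.

\begin{Corollary}
A simple singularity of dimension at least four has no birational,
strongly crepant categorical resolution. An ordinary double point of
dimension $d\geq2$ has one on some \'etale neighborhood if and only if
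$d\leq3$.
\end{Corollary}

The proof plays two statements against each other.
\begin{itemize}
\item[(1)] For a strongly crepant resolution, Hochschild homology and
cohomology agree up to a shift, and the cohomology ring is bounded. This
restricts the forms on the smooth locus that can extend to the resolution.
\item[(2)] A birational resolution can be completed to a smooth and proper
category, on whose Hochschild homology the circle action vanishes. This
forces certain exact forms to extend.
\end{itemize}

\subsection{Geometric resolutions}
For geometric resolutions, step (2) can be replaced by a direct
comparison with a resolution of singularities. Neither homogeneity nor
birationality is then needed.

\begin{Theorem}\label{thm:geom}
Let $x$ be an isolated complete intersection singularity of a Gorenstein
variety $X$ of dimension $d\geq3$. Let $\pi:\widetilde V\to V$ be a log
resolution of a neighborhood of $x$ which is an isomorphism away from
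$x$, with exceptional divisor $E$. If
\[ R^{d-2}\pi_*\Omega^1_{\widetilde V}(\log E)=0, \]
then $X$ has no geometric, strongly crepant categorical resolution.
\end{Theorem}

The hypothesis holds for $1$-rational singularities, since for them
$R\pi_*\Omega^1_{\widetilde V}(\log E)=\Omega^1_V$. A hypersurface
singularity is $1$-rational exactly when its minimal exponent is greater
than $2$, see~\cite{FL,MP}. For cones we can also treat smaller minimal
exponents, and the answer is complete.

\begin{Theorem}\label{thm:cone}
Let $d\geq4$ and $2\leq e\leq d$. The affine cone over a smooth
hypersurface of degree $e$ in $\mathbb P^d$ has a geometric, strongly
crepant categorical resolution on some \'etale neighborhood of the vertex
if and only if $e=d$.
\end{Theorem}

\begin{Remark}
We do not know whether Theorems~\ref{thm:geom} and~\ref{thm:cone} hold
for all birational resolutions, outside the cases covered by
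Theorem~\ref{thm:main}. We make no claim about resolutions that are
neither birational nor geometric.
\end{Remark}

\subsection{Comparison with earlier work}
Categorical resolutions exist in great generality, by
Kuznetsov--Lunts~\cite{KL}. Kuznetsov~\cite{Kuz1} constructed strongly
crepant ones from rectangular Lefschetz decompositions. He also defined a
weaker form of crepancy, for which Abuaf~\cite{Abu} proved broad
existence results. In particular, nodes have weakly crepant
resolutions~\cite{Cat,KS}. Theorem~\ref{thm:main} shows that, from
dimension four on, no other choice of birational resolution can be
strongly crepant.

The closest nonexistence results that we know concern non-commutative
crepant resolutions in the sense of~\cite{VdB}, which are endomorphism
rings of reflexive modules. Dao~\cite{Dao} excluded them for several
classes of hypersurfaces. \v Cesnavi\v cius~\cite{Ces} then proved a
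conjecture of Dao which excludes them for isolated complete intersection
singularities of dimension at least four. These are theorems about vector
bundles on the punctured spectrum, and they do not apply to general dg
categories.

Two ideas in our proof have precedents. Efimov~\cite{Efi} used Kaledin's
degeneration theorem to show that certain dg algebras have no categorical
resolution or compactification at all. The interpretation of first order
deformations as forms of type $(d-1,1)$ on the smooth locus, and the
question of whether they extend to a resolution, are basic to the
smoothing theory of Calabi--Yau varieties; see
Namikawa--Steenbrink~\cite{NS}.

\subsection{A look ahead}
The argument is easiest to follow for a node and a resolution by a
variety. We go through that case in the next section, which serves only
as motivation. The rest of the paper is outlined in~(\ref{subsec:plan}).

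\section{A motivating example}

\subsection{The node}
Let $X_0=\{x_0^2+\dots+x_d^2=0\}$ with $d\geq3$, and let $U$ be the
complement of the origin. The smoothing of the node defines a class
$\tau\in H^1(U,T_U)$ of weight $-2$ for the scaling action. The volume
form $\Omega_0$ has weight $d-1$. Contraction gives a class
\[ \eta=\iota_\tau\Omega_0\in H^1(U,\Omega^{d-1}_U) \]
of weight $d-3$.

\subsection{The main computation}
Suppose that $Z\to X_0$ is a crepant resolution. We ask whether $\eta$
extends to $Z$.

Since $\Omega_Z^{d-1}\cong T_Z$, an extension of $\eta$ is an extension
of $\tau$. Every class in $H^1(Z,T_Z)$ is nilpotent in the Hochschild
cohomology of $Z$. In the Hochschild cohomology of $X_0$, however, $\tau$
is the operator that makes free resolutions over a hypersurface
eventually periodic, and it is not nilpotent. So $\eta$ does not extend.

Now compactify $Z$ to $\overline Z$ by adding a quadric at infinity. The
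obstruction to extending $\eta$ is detected by its Mayer--Vietoris
boundary in $H^2(\overline Z,\Omega^{d-1})$, provided that $\eta$ has
positive weight. This is because forms that extend to infinity have
weight at most zero. For $d>3$ Cartan's formula shows that $\eta$ is
exact. The de Rham differential vanishes on the Hodge cohomology of
$\overline Z$, so the boundary is zero and $\eta$ does extend. This is a
contradiction. For $d=3$ the weight is zero and $\eta$ is not exact, in
agreement with the existence of small resolutions.

\subsection{Algebraic generalization}
There are much shorter proofs that $Z$ does not exist. The advantage of
this one is that each ingredient makes sense for a category. Polyvector
fields become Hochschild cohomology, forms become Hochschild homology, and
the de Rham differential becomes the Connes operator. Kaledin's theorem
takes the place of Hodge theory.

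\subsection{Plan of the paper}\label{subsec:plan}
Section~\ref{sec:pre} fixes notation and states the results that we
quote. Section~\ref{sec:bound} carries out the nilpotence argument. In
Section~\ref{sec:compact} we compactify a categorical resolution and
prove Theorem~\ref{thm:main}. Section~\ref{sec:geom} contains the proofs
of Theorems~\ref{thm:geom} and~\ref{thm:cone}. The appendix checks that
smoothness is a local property.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations and conventions}
Our dg categories are $\mathbb Z$-graded, small, pretriangulated and
idempotent complete. All functors are derived, and unadorned tensor
products of algebras are over $\C$. A category is smooth if it is
$\Perf(\Lambda)$ for a dg algebra $\Lambda$ that is perfect as a bimodule
over itself. If $\cC$ is $X$-linear and $V\to X$ is \'etale, we write
$\cC_V$ for the base change.

All the conditions of Definition~\ref{def:res} pass from $\cC$ to $\cC_V$
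for affine \'etale $V$. For (R1) this is Lemma~\ref{lem:local}, and for
geometricity it is base change for semiorthogonal
decompositions~\cite{Kuz3}. The other conditions are immediate, since
$\sHom$ commutes with flat base change.

\subsection{Hochschild invariants}
Hochschild homology $HH_*(\cC)$ is a module over the ring $HH^*(\cC)$
under the cap product. It carries a circle action, which induces the
Connes operator $B:HH_n\to HH_{n+1}$. We use four known results.

\begin{itemize}
\item[(H1)] An exact sequence of dg categories induces an exact triangle
of Hochschild complexes, compatibly with $B$ (Keller~\cite{Kel1}).
\item[(H2)] For a smooth variety $U$ there is a natural
Hochschild--Kostant--Rosenberg (HKR) isomorphism
\[ HH_n(\Perf U)\cong\bigoplus_{p-q=n}H^q(U,\Omega_U^p), \]
under which $B$ is the de Rham differential~\cite{Kel2,Wei}.
\item[(H3)] There is also an HKR isomorphism
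$HH^n(\Perf U)\cong\bigoplus_{p+q=n}H^q(U,\wedge^pT_U)$. After twisting
by the square root of the Todd class, the two isomorphisms take the cup
product to the wedge product and the cap product to contraction
(Calaque--Rossi--Van den Bergh~\cite{CRV}).
\item[(H4)] If $\cD$ is smooth and proper over $\C$, then its Hodge-to-de
Rham spectral sequence degenerates. In particular $B=0$ on $HH_*(\cD)$
(Kaledin~\cite{Kal}).
\end{itemize}
Signs in these identifications will play no role.

\subsection{The local model}\label{subsec:local}
Let $x$ be an isolated complete intersection singularity of dimension
$d\geq3$. Any \'etale neighborhood of $x$ can be shrunk to a connected
affine one of the form
\[ V=\Spec R,\qquad R=S/(f_1,\dots,f_c), \]
with $U=V\setminus\{x\}$ smooth. Here $S$ is \'etale over
$\C[x_1,\dots,x_N]$, $c\geq1$, and the $f_j$ form a regular sequence
vanishing to order at least two at $x$. We write $\m\subset R$ for the
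ideal of $x$, and
\[ \Omega_0=\frac{dx_1\wedge\dots\wedge dx_N}{df_1\wedge\dots\wedge df_c} \]
for the standard generator of $\omega_V$.

Since $R$ is Cohen--Macaulay,
\begin{equation}\label{eq:depth}
H^0(U,\cO)=R,\qquad H^q(U,\cO)=0\quad\text{for }0<q<d-1.
\end{equation}
The Jacobian matrix gives an exact sequence
\begin{equation}\label{eq:normal}
0\to T_U\to\cO_U^N\to\cO_U^c\to0.
\end{equation}
It shows that the Todd class of $U$ is $1$, so no twist is needed in
(H3). Together with~\eqref{eq:depth} it also gives
\[ H^1(U,T_U)=\coker(R^N\to R^c)=:T^1. \]
This is the space of first order deformations of $R$, and it has finite
length. Let $\tau_1,\dots,\tau_c\in T^1$ be the images of the basis
vectors of $R^c$. They form a basis of $T^1/\m T^1$, because the Jacobian
matrix vanishes at $x$. Contraction with $\Omega_0$ identifies $T^1$ with
\[ M=H^1(U,\Omega_U^{d-1}). \]
By (H2), $M$ is a direct summand of $HH_{d-2}(\Perf U)$.

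\section{The nilpotence bound}\label{sec:bound}

Throughout this section $V$ is as in~(\ref{subsec:local}), and $\cC$ is a
strongly crepant categorical resolution of $V$. It need not be birational
or geometric. By (R2) there is a functor
\[ \rho:\cC\to\Perf(U),\qquad \rho(F)=\sHom_V(\sO,F)|_U. \]
We denote by $\cI\subset HH_*(\Perf U)$ the image of $\rho_*$. It plays
the role of the space of forms that extend to the resolution, and our
goal is to bound it from above.

\subsection{The volume class}
The following lemma is a version of a standard computation with dualizing
complexes, compare~\cite{VdB2,Gin}.

\begin{Lemma}\label{lem:cy}
The ring $HH^*(\cC)$ is bounded. There is a class $\Omega\in HH_d(\cC)$
such that $a\mapsto a\cap\Omega$ is an isomorphism
$HH^i(\cC)\to HH_{d-i}(\cC)$ for every $i$.
\end{Lemma}

\begin{proof}
Let $\Lambda$ be the endomorphism algebra of a generator, modelled by a
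cofibrant dg $R$-algebra, and put $\Lambda^e=\Lambda\otimes\Lambda^{op}$.
By (R1), $\Lambda$ is perfect over $\Lambda^e$. By (R2) its cohomology is
bounded. Hence $\RHom_{\Lambda^e}(\Lambda,\Lambda)$ is bounded.

Choose a Noether normalization $P=\C[y_1,\dots,y_d]\subset R$. By (R2),
$\Lambda$ is perfect over $P$. Since $\RHom_P(R,P)\cong\omega_R\cong R$,
condition (R4) gives a bimodule isomorphism
$\Lambda\cong\RHom_P(\Lambda,P)$. Therefore
\begin{align*}
\Lambda^!:=\RHom_{\Lambda^e}(\Lambda,\Lambda\otimes\Lambda)
&\cong\RHom_{\Lambda^e}\big(\Lambda,\RHom_P(\Lambda,\Lambda\otimes P)\big)\\
&\cong\RHom_{\Lambda\otimes P}(\Lambda,\Lambda\otimes P).
\end{align*}
We compute the last complex with the Koszul resolution of $\Lambda$ over
$\Lambda\otimes P$ on the $d$ central elements
$y_i\otimes1-1\otimes y_i$. This resolution is compatible with left and
right multiplication by $\Lambda$, and it is self-dual up to a shift by
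$d$. So $\Lambda^![d]\cong\Lambda$ as bimodules.

Since $\Lambda$ is smooth,
$HH_n(\Lambda)=\Hom_{\Lambda^e}(\Lambda^![n],\Lambda)$, and the cap
product is composition. The isomorphism just constructed is the required
class $\Omega$.
\end{proof}

\subsection{Restriction to the smooth locus}
By (R3), $\Perf(V)$ is a full subcategory of $\cC$. Restricting to it, and
then to $U$, gives homomorphisms of graded $R$-algebras
\[ HH^*(\cC)\to HH^*(R)\to HH^*(\Perf U),\qquad a\mapsto a_V\mapsto a_U. \]
Let $\cA$ be the image of the composite.

\begin{Lemma}\label{lem:image}
There is a function $\varphi\in R$ such that
$\cI=\{\iota_b(\varphi\Omega_0):b\in\cA\}$.
\end{Lemma}

\begin{proof}
Pass to ind-completions, and view Hochschild cochains as endomorphisms of
the identity functor. Let $i^*=\sO\otimes-$, let $i_*$ be its right
adjoint, and let $j:U\to V$ be the inclusion. Then $a_V=i_*ai^*$ and
$a_U=j^*a_Vj_*$.

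The counit $i^*i_*\to\mathrm{id}$ becomes invertible after applying
$i_*$. Its naturality therefore gives $i_*a=a_Vi_*$. In the same way, the
unit $\mathrm{id}\to j_*j^*$ gives $j^*a_V=a_Uj^*$. Thus $a$ and $a_U$
induce the same class in $\Ext^*(\rho,\rho)$, where $\rho=j^*i_*$. By
functoriality of the cap product,
\[ \rho_*(a\cap\Omega)=a_U\cap\rho_*\Omega. \]
We have $\rho_*\Omega\in HH_d(\Perf U)=H^0(U,\Omega^d_U)=R\,\Omega_0$.
The claim now follows from Lemma~\ref{lem:cy} and (H3).
\end{proof}

\subsection{The bound}

\begin{Proposition}\label{prop:bound}
The projection of $\cI\cap HH_{d-2}(\Perf U)$ to $M$ is contained in
$\m M$.
\end{Proposition}

\begin{proof}
Let $a\in HH^2(\cC)$. By Lemma~\ref{lem:image} it is enough to show that
the component of $a_U$ in $H^1(U,T_U)=T^1$ lies in $\m T^1$.

Split a cocycle representing $a_V$ into its symmetric and antisymmetric
parts $b^+$ and $b^-$. Both are cocycles. The cocycle $b^-$ is a
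biderivation, and it restricts to the summand $H^0(U,\wedge^2T_U)$. The
cocycle $b^+$ defines a commutative first order deformation of $R$. It
restricts to the class
\[ \tau=\sum_j g_j\tau_j\in H^1(U,T_U) \]
of that deformation. We must show that $g_j(x)=0$ for all $j$.

Consider the ring homomorphism
\[ \chi:HH^*(R)\to HH^*(R,R/\m)=\Ext^*_R(\C,\C). \]
In characteristic zero, every vector field on $V$ vanishes at the
isolated singular point $x$. So $b^-$ takes values in $\m$, and
$\chi(b^-)=0$. The class $\chi(b^+)$ equals $\pm\sum_jg_j(x)\chi_j$,
where $\chi_j\in\Ext^2_R(\C,\C)$ is the cohomology operator attached to
$f_j$; see~\cite[Section 7]{SS}.

The $f_j$ vanish to order at least two, so $\Ext^*_R(\C,\C)$ is a nonzero
free module over the polynomial ring $\C[\chi_1,\dots,\chi_c]$; see
\cite[Section 10.2]{Avr}. Hence no nonzero linear combination of the
$\chi_j$ is nilpotent. But $a$ is nilpotent by Lemma~\ref{lem:cy}, and
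therefore so is $\chi(a_V)$. It follows that $g_j(x)=0$ for all $j$.
\end{proof}

\section{Compactification and the circle action}\label{sec:compact}

In this section we prove Theorem~\ref{thm:main}. Suppose that $X$ has a
birational, strongly crepant categorical resolution. By Artin
approximation~\cite[Corollary 2.6]{Art}, the given point of $X$ and the
origin of $X_0$ have a common \'etale neighborhood $(V,x)$. After
shrinking, $V$ is as in~(\ref{subsec:local}) with the given polynomials
$f_j$, and $x$ is the only point of $V$ over the origin.

Let $\cC$ be the base change of the resolution to $V$. By birationality,
$\rho$ identifies $\cC_U$ with $\Perf(U)$. We write $X_0=\Spec R_0$ and
$U_0=X_0\setminus\{0\}$.

\subsection{The part at infinity}
Let $z$ be a new variable of weight one, and put $Y=\Proj R_0[z]$. This
projective variety contains $X_0$ as the open set $z\neq0$. The
complement $Y^\circ=Y\setminus\{0\}$ of the origin is the coarse space of
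the smooth Deligne--Mumford stack
\[ \cU=[(U_0\times\mathbb A^1)/\Gm], \]
which contains $U_0$ as the open set $z\neq0$.

The category $\Perf(\cU)$ is $Y^\circ$-linear. Over the chart $x_i\neq0$
it is the category of perfect modules over the skew group algebra
\[ \big(R_0[z]/(x_i-1)\big)\rtimes\mu_{w_i}. \]
This algebra is smooth, being the skew group algebra of a finite group
acting on a smooth algebra. It is finite over the coordinate ring of the
chart.

\begin{Lemma}\label{lem:cap}
The image of $HH_*(\Perf\cU)\to HH_*(\Perf U_0)$ is contained in the sum
of the subspaces of weight at most zero, for the grading of $R_0$.
\end{Lemma}

\begin{proof}
The Hochschild complex is a presheaf on the \'etale site of $\cU$. By
HKR, its sheafification is $\bigoplus_p\Omega^p_{\cU}[p]$. So the map in
question factors through $\bigoplus_{p,q}H^q(\cU,\Omega^p_{\cU})$.

The stack $\cU$ is a line bundle over $D=[U_0/\Gm]$, with fiber
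coordinate $z$. The action of $\Gm$ on $U_0$ extends to $\cU$. It is
trivial on $D$, and $z$ has weight $-1$, because the coordinates on
$U_0\subset\cU$ are $x_i/z^{w_i}$. The direct image of $\Omega^p_{\cU}$
on $D$ is locally spanned over forms on $D$ by the elements $z^k$ and
$z^kdz$ with $k\geq0$. These have weight at most zero.
\end{proof}

\subsection{Gluing}

\begin{Proposition}\label{prop:glue}
There is a smooth and proper dg category $\overline\cC$ with a long exact
sequence
\[ HH_n(\overline\cC)\to HH_n(\cC)\oplus HH_n(\Perf\cU)\to HH_n(\Perf U)
\xrightarrow{\ \partial\ }HH_{n-1}(\overline\cC). \]
The middle map is the difference of $\rho_*$ and restriction, and
$\partial$ commutes with $B$ up to sign.
\end{Proposition}

\begin{proof}
The square
\[ \begin{CD} U @>>> V\\ @VVV @VVV\\ Y^\circ @>>> Y \end{CD} \]
is an elementary Nisnevich square. The categories $\cC$ and $\Perf(\cU)$
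both restrict to $\Perf(U)$ over $U$.

We use two results of To\"en~\cite{Toe}. Locally presentable dg categories
over a scheme satisfy \'etale descent. If such a category over a
quasi-compact separated scheme has a compact generator \'etale locally,
then it has a global compact generator. Hence the ind-completions of
$\cC$ and $\Perf(\cU)$ glue. The compact objects of the result form a
$Y$-linear category $\overline\cC$ with a generator $G$, and
\[ \overline\cC_V=\cC,\qquad\overline\cC_{Y^\circ}=\Perf(\cU). \]

By Lemma~\ref{lem:local}, $\overline\cC$ is smooth. The complex
$\sHom_Y(G,G)$ has bounded coherent cohomology, since this is true on $V$
and on each chart of $Y^\circ$. As $Y$ is projective, $\overline\cC$ is
proper.

Let $K$ be a perfect complex on $Y$ whose support is the origin. On
ind-completions, the kernel of restriction to $Y^\circ$ is generated by
the compact object $G\otimes K$. Pullback to $V$ identifies this kernel
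with the kernel of restriction from $V$ to $U$. By Neeman's localization
theorem~\cite{Nee} we obtain a map between two exact sequences
\[ \cD\to\overline\cC\to\Perf(\cU),\qquad\cD\to\cC\to\Perf(U) \]
which is the identity on the first term. Now apply (H1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The module $T^1$ has finite length, so pullback identifies
$H^1(U_0,\Omega^{d-1})$ with $M$. In particular $M$ is graded. The class
$\tau_j$ has weight $-e_j$, and $\Omega_0$ has weight
$\sum w_i-\sum e_j$. By $(\dagger)$, the class
\[ \eta=\iota_{\tau_1}\Omega_0\in M \]
has weight $w>0$. Define a linear functional on $M$ by
\[ \varepsilon\Big(\sum_jg_j\,\iota_{\tau_j}\Omega_0\Big)=g_1(x). \]
It satisfies $\varepsilon(\eta)=1$. It vanishes on $\m M$ and on all
homogeneous elements of weight different from $w$. Extend $\varepsilon$
by zero to the other HKR summands of $HH_{d-2}(\Perf U)$.

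Let $\xi$ be the Euler vector field. We have $d\eta=0$, because
$H^1(U,\Omega^d_U)=0$ by~\eqref{eq:depth}. Cartan's formula gives
$w\eta=L_\xi\eta=d\,\iota_\xi\eta$. So by (H2),
\[ \eta=B\beta,\qquad\beta=w^{-1}\iota_\xi\eta\in H^1(U,\Omega_U^{d-2}). \]
Applying (H4) to $\overline\cC$, we find
\[ \partial\eta=\pm B(\partial\beta)=0. \]
By Proposition~\ref{prop:glue} we can therefore write
\[ \eta=\rho_*\alpha+\gamma|_U,\qquad
\alpha\in HH_{d-2}(\cC),\quad\gamma\in HH_{d-2}(\Perf\cU). \]
Proposition~\ref{prop:bound} gives $\varepsilon(\rho_*\alpha)=0$.
Lemma~\ref{lem:cap} gives $\varepsilon(\gamma|_U)=0$. This contradicts
$\varepsilon(\eta)=1$, and the theorem is proved. \qed

\section{The geometric case}\label{sec:geom}

We return to an arbitrary $V$ as in~(\ref{subsec:local}). Let $\cC$ be a
geometric, strongly crepant categorical resolution of $V$. Let
$\pi:\widetilde V\to V$ be a log resolution which is an isomorphism over
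$U$, with exceptional divisor $E$. In this situation $\cI$ can be
determined exactly.

\subsection{Forms that extend}

\begin{Lemma}\label{lem:geom}
The space $\cI$ is the image of the restriction map
\[ \bigoplus_{p,q}H^q(\widetilde V,\Omega^p)\to\bigoplus_{p,q}H^q(U,\Omega^p). \]
\end{Lemma}

\begin{proof}
Let $\cC\subset\Perf(Z)$, with structure map $h:Z\to V$. The formula
$\rho(G)=h_*(\sO^\vee\otimes G)|_U$ defines a functor on all of
$\Perf(Z)$. This functor factors through the right adjoint
$\Perf(Z)\to\cC$ of the inclusion, since $\sO\in\cC$. So $\cI$ is also
the image of $HH_*(\Perf Z)$.

Components of $Z$ that map to $x$ contribute nothing, and we discard
them. Choose a projective modification $p:Z'\to Z$, which is an
isomorphism over $U$, such that $Z'$ is smooth and $hp$ lifts to a
morphism $q:Z'\to\widetilde V$. Define functors between $\Perf(Z)$ and
$\Perf(\widetilde V)$ by
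\[ \Theta(G)=q_*p^*(\sO^\vee\otimes G),\qquad\Psi(F)=\sO\otimes p_*q^*F. \]
Then $\Theta(G)|_U\cong\rho(G)$. The projection formula and (R3) give
$\rho(\Psi F)\cong F|_U$. Both are isomorphisms of dg functors. On
Hochschild homology they give the two required inclusions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:geom}}
We may replace $X$ by a neighborhood $V$ as above. Put
$F=\Omega^{d-1}_{\widetilde V}(\log E)(-E)$. This is a subsheaf of
$\Omega^{d-1}_{\widetilde V}$, and
$F^\vee\otimes\omega_{\widetilde V}\cong\Omega^1_{\widetilde V}(\log E)$.
By duality and the theorem on formal functions, $H^2_E(\widetilde V,F)$
is dual to $R^{d-2}\pi_*\Omega^1_{\widetilde V}(\log E)$, which is zero.
Hence $H^1(\widetilde V,F)\to M$ is surjective.

If $\cC$ existed, Lemma~\ref{lem:geom} would give $M\subset\cI$.
Proposition~\ref{prop:bound} would then give $M=\m M$. This is false,
since $M/\m M$ has dimension $c\geq1$. \qed

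\subsection{Proof of Theorem~\ref{thm:cone}}
Let $X_0=\{f=0\}\subset\mathbb A^{d+1}$ be the cone over
$E\subset\mathbb P^d$, and put $r=d+1-e$. The blow-up $\widetilde X_0$ of
the vertex is the total space of $\cO_E(-1)$. Its discrepancy is $r-1$,
so it is crepant when $e=d$. If $r>e$, then the minimal exponent
$(d+1)/e$ is greater than $2$, and Theorem~\ref{thm:geom} applies. We may
therefore assume that $2\leq r\leq e$. Since $e+r\geq5$, we have
$e\geq3$.

Suppose that $\cC$ exists on an \'etale neighborhood $V$ of the vertex,
shrunk as in~(\ref{subsec:local}), and take
$\widetilde V=\widetilde X_0\times_{X_0}V$. Let
\[ J=\C[x_0,\dots,x_d]/(\partial_0f,\dots,\partial_df) \]
be the Jacobian ring, so that $H^1(U,T_U)=J\tau$ with $\tau=\tau_1$.
From~\eqref{eq:normal} we obtain an exact sequence
\[ 0\to\wedge^2T_U\to\wedge^2\cO_U^{d+1}\to T_U\to0, \]
whose connecting map is multiplication by $\pm\tau$. Since $d\geq4$, the
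vanishing~\eqref{eq:depth} shows that $H^2(U,\wedge^2T_U)=J\tau^2$ is
free of rank one over $J$. For $k=1,2$ and homogeneous $g\in J$, the
class
\[ \eta_k(g)=\iota_{g\tau^k}\Omega_0\in H^k(U,\Omega^{d-k}) \]
has weight $\deg g-ke+r$.

We next determine which of these classes lie in $\cI$. The two groups
have finite length, so by flat base change the image in
Lemma~\ref{lem:geom} can be computed on $\widetilde X_0$. The direct image
of $\Omega^p_{\widetilde X_0}$ on $E$ has no negative weights, and its
weight zero part is $\Omega_E^p$. In positive weights it agrees with the
direct image of $\Omega^p_{X_0\setminus\{0\}}$. By the Lefschetz theorems,
$H^2(E,\Omega^{d-2}_E)$ is zero or is spanned by the square of the
hyperplane class, which restricts to zero on $X_0\setminus\{0\}$. We
conclude that
\begin{itemize}
\item[(a)] every $\eta_1(g)$ of positive weight lies in $\cI$;
\item[(b)] no nonzero $\eta_2(g)$ of weight at most zero lies in $\cI$.
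\end{itemize}

The form $\Omega_0$ has positive weight, so it lies in $\cI$. Hence the
function $\varphi$ of Lemma~\ref{lem:image} is a unit. Thus $\cI$ is the
contraction of $\Omega_0$ with the \emph{algebra} $\cA$.

Put $m=e-r+1$. The ring $J$ is generated in degree one, and it is nonzero
in every degree up to $(d+1)(e-2)$. We have
\[ 2m\leq2(e-1)\leq5(e-2)\leq(d+1)(e-2), \]
so there are $g,g'\in J_m$ with $gg'\neq0$. The classes $\eta_1(g)$ and
$\eta_1(g')$ have weight one. By (a), $g\tau$ and $g'\tau$ lie in $\cA$.
Their product lies in $\cA$ as well, so $\eta_2(gg')\in\cI$. This class
is nonzero and has weight $2-r\leq0$, contradicting (b). \qed

\appendix
\section{Locality of smoothness}

\begin{Lemma}\label{lem:local}
Let $Y$ be a separated scheme of finite type over $\C$, and let $\cD$ be
a $Y$-linear dg category with a generator.
\begin{itemize}
\item[(a)] If $\cD$ is smooth and $W\to Y$ is \'etale with $W$ affine,
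then $\cD_W$ is smooth.
\item[(b)] If $\{W_i\to Y\}$ is a finite Nisnevich cover by affine
schemes and each $\cD_{W_i}$ is smooth, then $\cD$ is smooth.
\end{itemize}
\end{Lemma}

\begin{proof}
The map $W\to Y$ is affine, so a generator of $\cD$ pulls back to a
generator of $\cD_W$. Smoothness then means that the diagonal bimodule is
compact.

The category of $\cD$-bimodules is linear over $Y\times Y$, and the
diagonal bimodule $\Delta_\cD$ is a direct image from the diagonal of
$Y$. Write $W\times_YW=W\sqcup W'$. Both pieces are closed in
$W\times W$. By flat base change, the pullback of $\Delta_\cD$ to
$W\times W$ is the direct sum of $\Delta_{\cD_W}$ and a bimodule supported
on $W'$. Pullback preserves compact objects, which proves (a).

For (b), consider the schemes $(W_i\times W_i)\setminus W_i'$ together
with the complement of the diagonal. They form a Nisnevich cover of
$Y\times Y$. The pullback of $\Delta_\cD$ to each member of this cover is
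compact. By Nisnevich descent, the functor $\RHom(\Delta_\cD,-)$ is a
finite limit of the corresponding functors on schemes \'etale over members
of the cover. Each of these commutes with direct sums. So $\Delta_\cD$ is
compact.
\end{proof}

\end{document}
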